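\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\hP}{{\widehat P}}
\newcommand{\hf}{{\widehat f}}

\title[Primitive divisors for surface automorphisms]{Simple intersections and primitive divisors for surface automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

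\begin{document}

\begin{abstract}
Consider an automorphism of dynamical degree greater than one of the affine plane or of a projective surface, over a function field of characteristic zero. We prove that, along a dense orbit of unbounded height, asymptotically all intersections with a non-periodic curve are simple. This solves the dynamical Lang--Siegel problem for these maps and gives an unconditional analog of Zsigmondy's theorem. In this setting it answers questions of Silverman and of Hsia and Kawaguchi.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In 1892, Zsigmondy \cite{Zs} proved that if $a>b>0$ are coprime integers and $n>6$, then $a^n-b^n$ has a prime factor which divides no earlier term of the sequence. Such a prime is called \emph{primitive}. The proof shows that the $n$-th term is large, while the primes which have already appeared account for only a small part of it. For this one must know that an old prime cannot return to a very high power, and that information comes from the group law.

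A sequence obtained by iterating a rational function has no group law. Silverman \cite{Sil93} used Roth's theorem to bound the contribution of any one prime, and Ingram and Silverman \cite{IS} deduced a Zsigmondy theorem when the target point is preperiodic. For a wandering target one has to control multiplicities at all primes at once. Gratton, Nguyen and Tucker \cite{GNT} did this under the $abc$ conjecture. Over function fields of characteristic zero their results, and the refinements in \cite{GNT2}, are unconditional because of a deep theorem of Yamanoi \cite{Yam}.

In higher dimension the target is a divisor, and much less is known. Silverman \cite{Sil13} proved a Zsigmondy theorem for polarized endomorphisms, over number fields and over function fields of characteristic zero, assuming Vojta's conjecture with truncated counting function. He asked there what happens for automorphisms of K3 surfaces and for regular affine automorphisms. The later results of Matsuzawa \cite{MatV} also assume Vojta's conjecture. Even showing that a single prime makes a negligible contribution, which is the \emph{dynamical Lang--Siegel problem}, is difficult. The general unconditional results \cite{MatLS}, stated over number fields, either take the target to have dimension zero or exclude a set of iterates of density zero. For automorphisms the obstacle is easy to see. In dimension one the preimages of the target supply many points at which to apply Diophantine approximation, but the preimage of an irreducible divisor under an automorphism is still irreducible.

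We settle both problems for surface automorphisms over function fields. Let $k$ be an algebraically closed field of characteristic zero, let $B$ be a smooth projective curve over $k$, and let $K=k(B)$. The places $v$ of $K$ are the points of $B$. Let $D$ be a reduced curve on a surface $X$ over $K$, and let $Q\in X(K)$ lie outside $D$. If $X$ is smooth and projective, fix a regular projective model over $B$, and let $m_v(Q,D)$ be the intersection multiplicity above $v$ of the section $Q$ with the closure of $D$. If $X=\bA^2$, fix a squarefree equation $F$ for $D$, and let $m_v(Q,D)=\max\{0,v(F(Q))\}$.

\begin{theorem}\label{main}
Let $X$ be the affine plane or a smooth projective geometrically irreducible surface over $K$. Let $f$ be an automorphism of $X$ with dynamical degree $\lambda>1$, and let $D\subset X$ be a nonempty reduced curve with no periodic component. Let $P\in X(K)$, and suppose that the points $P_n=f^n(P)$, $n\ge0$, are Zariski dense and have unbounded height. Then $P_n\notin D$ for large $n$, and there is a constant $c>0$ such that
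\[
\sum_v m_v(P_n,D)\sim c\lambda^n
\qquad\text{and}\qquad
\#\{v: m_v(P_n,D)=1\}\sim c\lambda^n .
\]
\end{theorem}

For $X=\bA^2$ the hypotheses on density and on periodic components hold automatically (Lemma~\ref{henon}). For a non-isotrivial H\'enon map, the hypothesis on heights says only that $P$ is not periodic \cite{GV}. We assume nothing about the degree or the singularities of $D$. Characteristic zero is necessary: if $f$ and $F$ are defined over $\mathbb F_p$ and the coordinates of $P$ are $p$-th powers, then every multiplicity is divisible by $p$.

The height of $P_n$ has order $\lambda^n$. Thus Theorem~\ref{main} gives $m_v(P_n,D)=o(h(P_n))$ uniformly in $v$, which is the Lang--Siegel property. On a projective surface it gives Vojta's truncated inequality along the orbit (Remark~\ref{vojta}). It also leads to Theorem~\ref{zsig}, which provides exponentially many primitive divisors for every large $n$, and to Theorem~\ref{periods}, on the exact periods of the reductions of a symmetric point of a reversible map. The latter answers, in characteristic zero, a question of Hsia and Kawaguchi \cite[Remark 5.10]{HK}.

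Theorem~\ref{main} comes from Theorem~\ref{excess}, which bounds the multiple intersections for automorphisms in any dimension, under an inequality between dynamical degrees. A multiple intersection of $P_n$ with $D$ is an intersection of the first jet of $P_n$ with the space of jets of $D$, and that space has codimension two. Matsuzawa \cite{MatGCD} showed how to bound intersections of an orbit with a subscheme of codimension at least two: one pulls the subscheme back by a large iterate and passes a hypersurface of low degree through it. We apply his idea to the automorphism induced by $f$ on jets. Lifting curves in order to count tangencies with an auxiliary polynomial is also familiar in incidence geometry \cite{ESZ}. The difficulty is that the points $P_n$ may satisfy a differential equation, so that on the closure of their jets the codimension drops to one. In that case we use the method of Jouanolou \cite{Jou} to find a first integral, and its poles restore the lost codimension.

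The paper is arranged as follows. Section~\ref{notation} sets up local heights, dynamical degrees and jets. Section~\ref{proofs} proves Theorem~\ref{excess}, determines the growth of heights on surfaces, and deduces Theorem~\ref{main}. Section~\ref{primitive} treats primitive divisors and periods. Section~\ref{further} describes what remains open, including the case of number fields.

\section{Notation}\label{notation}

\subsection{Valuations and heights}
Let $M_K$ be the set of places of $K$, viewed as valuations with value group $\bZ$. We write $O_v(1)$ for a quantity of absolute value at most $\gamma_v$, where $\gamma_v$ does not depend on the point under consideration and is zero for all but finitely many $v$. An identity which holds up to $O_v(1)$ is therefore exact outside a fixed finite set of places. We put $x^+=\max\{x,0\}$.

A \emph{variety} is an integral quasi-projective scheme over $K$. Each variety is given an embedding in a projective space, and hence the height
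\[
h(x_0:\dots:x_M)=-\sum_{v\in M_K}\min_i v(x_i).
\]
Any morphism $\varphi$ of varieties satisfies $h(\varphi(Q))=O(h(Q)+1)$. A sequence of points of a variety is \emph{generic} if each proper closed subset contains only finitely many of its terms.

\subsection{Local heights}
We recall the formalism of \cite[Chapter 10]{Lang} and \cite{Sil87}. If $U$ is affine, a set of pairs $(Q,v)\in U(K)\times M_K$ is \emph{bounded in $U$} if each $g\in K[U]$ satisfies $v(g(Q))\ge -O_v(1)$ on that set.

\begin{definition}
Let $\Sigma\subset M_K$. A sequence $(Q_n)$ in $Y(K)$ is \emph{$\Sigma$-bounded} if the pairs $(Q_n,v)$ with $v\in\Sigma$ can be divided into finitely many sets, each bounded in an affine open subset of $Y$.
\end{definition}

Such a division can then be made subordinate to any finite affine open cover. Morphisms preserve boundedness, and on a projective variety every sequence is $M_K$-bounded.

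Let $Z\subset Y$ be a closed subscheme. On each of the affine open sets choose generators $g_1,\dots,g_s$ for the ideal of $Z$, and for the pairs assigned to that set put
\[
m_v(Q_n,Z)=\bigl(\min_i v(g_i(Q_n))\bigr)^+ .
\]
Up to $O_v(1)$ this is independent of the choices, and for $v\in\Sigma$ it agrees with the definitions in Section~\ref{intro}. The following hold along a $\Sigma$-bounded sequence, for $v\in\Sigma$.

\begin{itemize}
\item[(L1)] $m_v(Q_n,Z\cap Z')=\min\{m_v(Q_n,Z),m_v(Q_n,Z')\}+O_v(1)$.
\item[(L2)] If $Z\subset Z_1\cup\dots\cup Z_s$ as sets, then there is an integer $e$ such that $m_v(Q_n,Z)\le e\sum_i m_v(Q_n,Z_i)+O_v(1)$.
\item[(L3)] $m_v(\varphi(Q_n),Z)=m_v(Q_n,\varphi^{-1}(Z))+O_v(1)$ for any morphism $\varphi$.
\item[(L4)] If $Z$ is reduced and a form $G$ of degree $d$ vanishes on $Z$, then $\sum_{v\in\Sigma}m_v(Q_n,Z)\le d\,h(Q_n)+O(1)$ whenever $G(Q_n)\ne0$.
\end{itemize}

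Property (L2) is the Nullstellensatz. For (L4), let $x$ be a vector of coordinates for $Q_n$. The number $v(G(x))-d\min_i v(x_i)$ is at least $-O_v(1)$ at every place, and at least $m_v(Q_n,Z)-O_v(1)$ on $\Sigma$. By the product formula its sum over all places is $d\,h(Q_n)$.

\subsection{Dynamical degrees}
Let $g$ be an automorphism of a geometrically integral variety $Y\subset\bP^M$ of dimension $N$. Let $\Gamma_j\subset\bP^M\times\bP^M$ be the closure of the graph of $g^j$, and let $H_1,H_2$ be the hyperplane classes of the two factors. For $0\le i\le N$ we set
\[
\deg_i(g^j)=H_1^{N-i}\cdot H_2^{i}\cdot\Gamma_j,
\qquad
\lambda_i(g)=\lim_{j\to\infty}\deg_i(g^j)^{1/j}.
\]
These limits exist and are birational invariants \cite{Dang}. They satisfy $1\le\lambda_i(g)\le\lambda_1(g)^i$, $\lambda_i(g^b)=\lambda_i(g)^b$ and $\lambda_i(g)=\lambda_{N-i}(g^{-1})$. On a surface $\lambda_2(g)=1$, and $\lambda_1(g)$ is called the dynamical degree.

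\subsection{Jets}
Fix a nonzero $k$-derivation $\delta$ of $K$. Its kernel is $k$. It preserves the local ring of all but finitely many places, and for $a\in K$ we have
\begin{equation}\label{delta}
v(\delta a)\ge v(a)-1-O_v(1),\qquad h(\delta a)\le 2h(a)+O(1).
\end{equation}

For $G\in K[x_1,\dots,x_M]$, let $G^\delta$ be obtained by applying $\delta$ to the coefficients, and put
\[
\partial G=G^\delta+\sum_i\frac{\partial G}{\partial x_i}\,u_i .
\]
If $Y\subset\bA^M$ is a closed subscheme, its \emph{first jet scheme} $JY\subset\bA^{2M}$ is defined by the equations $G=\partial G=0$, for $G$ in the ideal of $Y$. This construction is functorial and glues; see \cite{Buium}. For any quasi-projective $Y$ it gives an affine morphism $\pi:JY\to Y$ of finite type, so that $JY$ is quasi-projective. It also gives a derivation $\partial:\cO_Y\to\pi_*\cO_{JY}$ extending $\delta$, and a map $\nabla:Y(K)\to JY(K)$ which in coordinates is $x\mapsto(x,\delta x)$. These are related by
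\begin{equation}\label{chain}
(\partial g)(\nabla Q)=\delta(g(Q)).
\end{equation}

Suppose that $X$ is smooth. Then $JX\to X$ is a torsor under the tangent bundle. An automorphism $f$ of $X$ induces an automorphism $\hf$ of $JX$, which is affine-linear on the fibers. We have $\pi\hf=f\pi$, $\hf\,\nabla=\nabla f$, and $\hf(JD)=J(f(D))$ for every closed subscheme $D$.

\begin{lemma}\label{jets}
Let $(Q_n)$ be a $\Sigma$-bounded sequence in a smooth variety $X$. Then $(\nabla Q_n)$ is $\Sigma$-bounded in $JX$, and $h(\nabla Q_n)=O(h(Q_n)+1)$. If $D$ is an effective divisor, $Q_n\notin D$ and $v\in\Sigma$, then
\[
(m_v(Q_n,D)-1)^+\le m_v(\nabla Q_n,JD)+O_v(1).
\]
\end{lemma}

\begin{proof}
Cover $X$ by finitely many affine open sets on which $D$ is principal. Over each of them $\nabla Q_n$ has coordinates $(x(Q_n),\delta x(Q_n))$. The first two assertions follow from \eqref{delta} and the fact that $\delta$ preserves almost every local ring. If $g$ is a local equation of $D$, then $JD$ is defined by $g$ and $\partial g$. The last assertion now follows from \eqref{chain} and \eqref{delta}, applied to $a=g(Q_n)$.
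\end{proof}

\section{Proofs of the main theorems}\label{proofs}

Most of this section is devoted to the following statement. Theorem~\ref{main} will follow once it is combined with the growth of heights on surfaces.

\begin{theorem}\label{excess}
Let $f$ be an automorphism of a smooth geometrically integral variety $X$ of dimension at least two. Let $P\in X(K)$, and suppose that the sequence $P_n=f^n(P)$ is Zariski dense and $\Sigma$-bounded. Suppose that $h(P_n)=O(\alpha^n)$ for a positive number $\alpha$ with
\[
\alpha^2>\max\{\lambda_1(f),\lambda_2(f)\}.
\]
Then every reduced effective divisor $D$ with no periodic component satisfies
\[
\sum_{v\in\Sigma}(m_v(P_n,D)-1)^+=o(\alpha^n).
\]
\end{theorem}

We quote three results. The first two were originally proved over $\bC$, and hold over $K$ by the Lefschetz principle.

\begin{proposition}[Bell--Ghioca--Tucker {\cite[Theorem 1.3]{BGT}}]\label{DML}
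Let $g$ be an automorphism of a variety $Y$, let $Q\in Y(K)$, and let $Z\subset Y$ be closed. Then $\{n\ge0:g^n(Q)\in Z\}$ is the union of a finite set and finitely many infinite arithmetic progressions.
\end{proposition}

In particular, a dense orbit is generic. Indeed, if a proper closed set $Z$ contained $g^{a+bn}(Q)$ for all $n\ge0$, then finitely many images of $Z$ under powers of $g$ would cover the orbit.

\begin{proposition}[Dinh--Nguy\^en \cite{DN}; see also \cite{Dang}]\label{product}
Let $\pi:Y\to X$ be a dominant morphism of geometrically integral varieties, of relative dimension $e$. Let $g$ and $f$ be automorphisms with $\pi g=f\pi$. For $0\le b\le e$, let $\lambda_b(g|\pi)$ be the exponential growth rate, as $j\to\infty$, of the degree of $H_1^{e-b}\cdot H_2^b$ on the closure of the graph of $g^j$ restricted to a general fiber of $\pi$. These numbers are birational invariants, and
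\[
\lambda_i(g)=\max_{a+b=i}\lambda_a(f)\,\lambda_b(g|\pi).
\]
\end{proposition}

\begin{lemma}[Chardin \cite{Chardin}]\label{hilbert}
Let $Z\subset\bP^M_K$ be a reduced closed subscheme of pure dimension $r$. The forms of degree $d\ge1$ which vanish on $Z$ have codimension at most $\deg(Z)\binom{d+r}{r}$ among all forms of degree $d$.
\end{lemma}

The next proposition is a variant of the main theorem of \cite{MatGCD}. We need it for singular varieties over $K$, so we give a proof, which is short for automorphisms.

\begin{proposition}\label{gcd}
Let $g$ be an automorphism of a geometrically integral variety $Y$ of dimension $N\ge2$. Suppose that the sequence $Q_n=g^n(Q)$ is generic and $\Sigma$-bounded, and that $h(Q_n)=O(\alpha^n)$ with $\alpha>\lambda_2(g)^{1/2}$. Then every closed subscheme $Z$ of codimension at least two satisfies
\[
\sum_{v\in\Sigma}m_v(Q_n,Z)=o(\alpha^n).
\]
\end{proposition}

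\begin{proof}
We may assume that $Z$ is nonempty. Its closure is cut out by forms of some degree $a$. Two general such forms $G_1,G_2$ cut $\overline Y$ in pure codimension two. By (L2), we may replace $Z$ by $Y\cap\{G_1=G_2=0\}$, with its reduced structure.

Put $Z_j=g^{-j}(Z)$. We claim that
\begin{equation}\label{degZ}
\deg\overline{Z_j}\le a^2\deg_2(g^j).
\end{equation}
Identify $Y$ with an open subset of $\Gamma_j$ by the first projection. Intersect $\Gamma_j$ with the divisor of $G_1$ on the second factor, and discard the components which do not meet $Y$. On the components that remain, the form $G_2$ on the second factor is not identically zero. Its divisor on them is an effective cycle which contains every component of the closure of $Z_j$. Since $H_1$ and $H_2$ are nef, the degree of this cycle with respect to $H_1$ is at most $a^2H_1^{N-2}\cdot H_2^2\cdot\Gamma_j$. This proves \eqref{degZ}.

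By Noether normalization, the forms of degree $d$ which vanish on $Y$ have codimension at least
\[
\binom{d+N}{N}>\frac{d^2}{N^2}\binom{d+N-2}{N-2}.
\]
Let $d_j=\lceil Na\deg_2(g^j)^{1/2}\rceil$. By Lemma~\ref{hilbert} and \eqref{degZ}, some form of degree $d_j$ vanishes on $Z_j$ but not on $Y$.

Fix $j$. Since the sequence is generic, this form does not vanish at $Q_{n-j}$ when $n$ is large. Then (L3) and (L4) give
\[
\sum_{v\in\Sigma}m_v(Q_n,Z)
=\sum_{v\in\Sigma}m_v(Q_{n-j},Z_j)+O(1)
\le C d_j\alpha^{n-j}+O(1),
\]
where $C$ does not depend on $j$ or $n$, and $O(1)$ does not depend on $n$. As $\alpha>1$, we obtain
\[
\limsup_{n\to\infty}\ \alpha^{-n}\sum_{v\in\Sigma}m_v(Q_n,Z)\le Cd_j\alpha^{-j}.
\]
The right side tends to zero as $j\to\infty$, because $\alpha^2>\lambda_2(g)$.
\end{proof}

Our source of first integrals is a form of Jouanolou's theorem \cite{Jou}. Versions for differential fields go back to Hrushovski; see \cite{BLLM}. The proof below follows the argument of Jouanolou and Ghys \cite{Ghys}. For a prime divisor $Z$ which meets the smooth locus of a variety, we write $\cO_Z$ for the local ring at its generic point and $\fm_Z$ for the maximal ideal.

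\begin{lemma}\label{jouanolou}
Let $V$ be a variety, let $\eta_0,\dots,\eta_e$ be $k$-derivations of $L=K(V)$, and let $L_0$ be their common kernel. Suppose that there are infinitely many prime divisors $Z_j$, meeting the smooth locus of $V$, such that $\eta_i(\fm_{Z_j})\subset\fm_{Z_j}$ for all $i$. Then $L_0\cap\fm_{Z_j}\ne0$ for some $j$.
\end{lemma}

\begin{proof}
Suppose not. Since $L_0$ is a field and $\cO_{Z_j}$ is a valuation ring, we have $L_0\subset\cO_{Z_j}$ for all $j$. The field $L$ is finitely generated over $k$, hence over $L_0$. By resolution of singularities it is the function field of a smooth projective variety $Y$ over $L_0$.

We first transfer the divisors to $Y$. Let $A$ be the ring of a nonempty affine open subset of $V$. It is a localization of a finitely generated $k$-algebra $R$. Choose a nonempty affine open subset of $Y$ whose ring $A'$ contains $R$. For all but finitely many $j$, the ring $\cO_{Z_j}$ is a localization of $A$ and contains a fixed finite set of generators of $A'$ over $L_0$. Then $R\subset A'\subset\cO_{Z_j}$, so $\cO_{Z_j}$ is the localization of $A'$ at $A'\cap\fm_{Z_j}$. It is therefore the local ring of a prime divisor $Y_j$ of $Y$. We discard the other indices.

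The $\eta_i$ are rational vector fields on $Y$. Choose an effective divisor $E$ which bounds their poles. If $z_j$ is a local equation of $Y_j$, then $\eta_i(z_j)/z_j$ has no pole along $Y_j$. Hence it is a local section of $\cO_Y(E)$.

Let $W$ be the $L_0$-vector space of rational $1$-forms on $Y$ which can be written locally as
\[
\sum_j c_j\frac{dz_j}{z_j}+(\text{a regular form}),
\]
where the $c_j\in L_0$ are almost all zero and do not depend on the open set. Such a form determines the $c_j$. The obstruction to realizing a given family $(c_j)$ depends linearly on the family, and lies in the finite dimensional space $H^1(Y,\Omega^1_Y)$. Thus $W$ has infinite dimension. The same is true of the kernel $W_0$ of the linear map
\[
W\longrightarrow H^0(Y,\Omega^2_Y)\oplus H^0(Y,\cO_Y(E))^{e+1},
\qquad
\omega\longmapsto(d\omega,\omega(\eta_0),\dots,\omega(\eta_e)).
\]

Choose $\omega_1,\dots,\omega_s\in W_0$ forming a basis of the $L$-span of $W_0$. Let $\omega=\sum_l g_l\omega_l$ be any element of $W_0$. Then $\sum_l dg_l\wedge\omega_l=0$, and contraction with $\eta_i$ gives $\sum_l\eta_i(g_l)\omega_l=0$. Hence every $g_l$ lies in $L_0$. So $W_0$ has dimension $s$ over $L_0$, a contradiction.
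\end{proof}

\begin{lemma}\label{integral}
Let $X$, $f$, $P$ and $D$ be as in Theorem~\ref{excess}, and put $\hP_n=\nabla P_n$. Suppose that $(\hP_n)$ is a generic sequence in a closed subvariety $V\subset JX$ with $\hf(V)=V$. Let $Z$ be a prime divisor of $V$ which is contained in $JD$ and dominates a component of $D$. Then $Z$ meets the smooth locus of $V$, and there is a function $g\in\fm_Z$ such that $g(\hP_n)\in k^*$ for all large $n$.
\end{lemma}

\begin{proof}
The map $\pi:V\to X$ is dominant, so $\partial$ gives a derivation $K(X)\to K(V)$. Let $D_0$ be the component dominated by $Z$, and put $Z_j=\hf^j(Z)$ and $D_j=f^j(D_0)$ for $j\ge0$. The $D_j$ are distinct, and so are the $Z_j$.

The open subset of $V$ on which $\pi$ is smooth is nonempty and stable under $\hf$. Its complement contains only finitely many prime divisors, and therefore contains none of the $Z_j$. It follows that $V$ is smooth at the generic point of $Z_j$, and that a local equation $z_j\in K(X)$ of $D_j$ generates $\fm_{Z_j}$. Since $D$ is reduced, $z_j$ is also an equation of $f^j(D)$ near the generic point of $D_j$. As $Z_j\subset J(f^j(D))$, we conclude that
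\begin{equation}\label{invariant}
\partial z_j\in\fm_{Z_j}.
\end{equation}

Extend $\partial$ to a derivation $\eta_0$ of $K(V)$, and let $\eta_1,\dots,\eta_e$ be a basis for the derivations of $K(V)$ over $K(X)$. Each $\eta_i$ maps $K$ into $K$. By applying it to generators of an affine coordinate ring of $V$, we see that it preserves $\cO_{Z_j}$ for all but finitely many $j$. It then preserves $\fm_{Z_j}$ as well, by \eqref{invariant} if $i=0$, and because $\eta_i(z_j)=0$ if $i\ge1$. By Lemma~\ref{jouanolou}, for some $j$ there is a nonzero $g_0\in\fm_{Z_j}$ which is killed by every $\eta_i$.

Since $\eta_1,\dots,\eta_e$ kill $g_0$, it is algebraic over $K(X)$. Let $R(T)=\sum_l r_lT^l$ be its minimal polynomial. Applying $\eta_0$ to $R(g_0)=0$ gives
\begin{equation}\label{first}
\sum_l(\partial r_l)\,g_0^l=0 .
\end{equation}
For large $n$, the $r_l$ are regular at $P_n$, and both $g_0$ and $R'(g_0)$ are regular and nonzero at $\hP_n$. Put $c_n=g_0(\hP_n)$, and apply $\delta$ to the relation $\sum_l r_l(P_n)c_n^l=0$. By \eqref{chain} and \eqref{first}, what remains is $R'(g_0)(\hP_n)\,\delta c_n=0$. Hence $c_n\in k^*$, and we may take $g=g_0\circ\hf^j$.
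\end{proof}

\begin{proof}[Proof of Theorem~\ref{excess}]
The points $\hP_n=\nabla P_n$ form an orbit of $\hf$. Among the closures of the sets $\{\hP_{a+bn}:n\ge0\}$, with $a\ge0$ and $b\ge1$, choose a minimal one and call it $V$. By minimality and Proposition~\ref{DML}, a proper closed subset of $V$ contains $\hP_{a+bn}$ for only finitely many $n$. Thus $V$ is irreducible, this subsequence is generic in $V$, and $\hf^b(V)=V$. The same statements hold for the subsequence $(\hP_{a+i+bn})$ and the variety $\hf^i(V)$, for $0\le i<b$. It is enough to treat each of these subsequences. Replacing $(f,P,\alpha)$ by $(f^b,P_{a+i},\alpha^b)$ preserves the hypotheses, so we may assume that $(\hP_n)$ is generic in $V$ and that $\hf(V)=V$. The variety $V$ dominates $X$. It is geometrically integral, since its $K$-points are dense.

Let $N=\dim X$, and trivialize $JX$ over a dense open subset of $X$. This gives a birational model of $V$ inside $\overline X\times\bP^N$. On a general fiber, $\hf^j$ is the restriction of a linear automorphism of $\bP^N$. Hence the relative degrees of $\hf^j$ all equal the degree of that fiber, and $\lambda_b(\hf|_V\,|\,\pi)=1$ for every $b$. Proposition~\ref{product} yields
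\[
\lambda_2(\hf|_V)\le\max\{\lambda_1(f),\lambda_2(f)\}<\alpha^2 .
\]
In view of Lemma~\ref{jets}, Proposition~\ref{gcd} applies both to $(\hP_n)$ in $V$ and to $(P_n)$ in $X$.

The closed set $V\cap JD$ is not all of $V$, because it lies over $D$. By Lemma~\ref{jets}, (L2) and (L3), it suffices to prove that
\begin{equation}\label{goal}
\sum_{v\in\Sigma}m_v(\hP_n,Z)=o(\alpha^n)
\end{equation}
for each irreducible component $Z$ of $V\cap JD$, with its reduced structure.

\emph{Case 1. The codimension of $Z$ in $V$ is at least two.}
Then \eqref{goal} is Proposition~\ref{gcd} for $V$.

\emph{Case 2. The codimension of $\overline{\pi(Z)}$ in $X$ is at least two.}
Then we have $m_v(\hP_n,Z)\le m_v(P_n,\overline{\pi(Z)})+O_v(1)$, and \eqref{goal} follows from Proposition~\ref{gcd} for $X$.

\emph{Case 3. The component $Z$ is a divisor of $V$ and dominates a component of $D$.}
Let $g$ be given by Lemma~\ref{integral}. Let $Z'\subset V$ be defined by the ideal sheaf of those functions $s$ for which $sg$ is regular. Since $g\in\cO_Z$, the subscheme $Z'$ does not contain $Z$. On an affine open set, let $s$ be one of a fixed set of generators for the ideal of $Z'$. The regular function $sg$ lies in the ideal of $Z$. For large $n$ we have $g(\hP_n)\in k^*$, so the pairs $(\hP_n,v)$ assigned to this open set satisfy
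\[
v\bigl(s(\hP_n)\bigr)=v\bigl((sg)(\hP_n)\bigr)\ge m_v(\hP_n,Z)-O_v(1).
\]
Thus $m_v(\hP_n,Z)\le m_v(\hP_n,Z')+O_v(1)$, and (L1) gives
\[
m_v(\hP_n,Z)=m_v(\hP_n,Z\cap Z')+O_v(1).
\]
As $Z\cap Z'$ has codimension at least two in $V$, Proposition~\ref{gcd} proves \eqref{goal}.
\end{proof}

We now turn to the growth of heights on surfaces. The next two lemmas are essentially known; compare \cite{BS} for the first and \cite{Kaw} for the second. We prove them in the form we need over $K$.

\begin{lemma}\label{henon}
Let $f$ be an automorphism of $\bA^2$ with dynamical degree $\lambda>1$, and suppose that the points $P_n=f^n(P)$ have unbounded height. There is a finite nonempty set $T\subset M_K$ such that
\begin{enumerate}
\item the sequence $(P_n)$ is $(M_K\setminus T)$-bounded;
\item for each $v\in T$ and each nonconstant $F\in K[x,y]$, there is a number $c_v>0$ with $v(F(P_n))=-c_v\lambda^n+O(1)$ for large $n$.
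\end{enumerate}
Moreover $h(P_n)\asymp\lambda^n$, the orbit is Zariski dense, and $f$ has no periodic curve.
\end{lemma}

\begin{proof}
Let $T$ be the set of places at which the coordinates of the $P_n$ are unbounded. At almost every place all the $P_n$ are integral. So $T$ is finite and (1) holds. It is nonempty because the heights are unbounded.

To prove (2), we may make a finite extension of $K$ and a polynomial change of coordinates. By the theorem of Friedland and Milnor \cite{FM}, we may then assume that
\[
f=f_r\circ\dots\circ f_1,\qquad f_i(x,y)=(y,\,p_i(y)+a_ix),
\]
where $a_i\ne0$, $d_i=\deg p_i\ge2$ and $\lambda=d_1\cdots d_r$. Extend the indices to $\bZ$ with period $r$. Define $x_i\in K[x,y]$ and $w_i>0$, for $i\in\bZ$, by
\[
x_0=x,\quad x_1=y,\quad x_{i+1}=p_i(x_i)+a_ix_{i-1};
\qquad w_0=1,\quad w_{i+1}=d_iw_i .
\]
Then $x_i\circ f=x_{i+r}$ and $w_{i+r}=\lambda w_i$. Put $\xi_i=x_i(P)$.

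Fix $v\in T$, write $|\cdot|=\exp(-v(\cdot))$, and let $b_i$ be the leading coefficient of $p_i$. Choose $R$ such that, for all $i$ and all $|z|>R$,
\[
|p_i(z)|=|b_i||z|^{d_i}>\max\{1,|a_i|\}\,|z| .
\]
There is an index $i\ge1$ for which $|\xi_i|$ exceeds $R$ and all of $|\xi_0|,\dots,|\xi_{i-1}|$. By induction, $|\xi_{i+1}|=|b_i||\xi_i|^{d_i}>|\xi_i|$ from that index on. Summing the successive differences of $w_i^{-1}\log|\xi_i|$ gives
\begin{equation}\label{green}
\log|\xi_i|=Gw_i+O(1)
\end{equation}
for large $i$. Here $G>0$, because the $\xi_i$ are unbounded.

The monomials $\prod_i x_i^{e_i}$ with $0\le e_i<d_i$ span $K[x,y]$. Indeed, the recurrence replaces a factor $x_i^{d_i}$ by terms of smaller total degree in the $x_l$. Give such a monomial the weight $\sum_i e_iw_i$. Distinct monomials have distinct weights, since $w_i$ exceeds every finite partial sum of $\sum_{l<i}(d_l-1)w_l$. An expression for $F$ in these monomials therefore has a single term of greatest weight $w$, and $w>0$. Since $x_i(P_n)=\xi_{i+rn}$, it follows from \eqref{green} that $\log|F(P_n)|=Gw\lambda^n+O(1)$ for large $n$. This proves (2).

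Taking $F=x$ and $F=y$ gives $h(P_n)\asymp\lambda^n$. By (2), no nonzero polynomial vanishes on the orbit. Finally, a periodic curve would have an equation with $F\circ f^b=cF$ for some $b\ge1$ and $c\in K^*$, and this contradicts (2).
\end{proof}

\begin{lemma}\label{projective}
Let $X$, $f$ and $P$ be as in Theorem~\ref{main}, with $X$ projective. There are a number $a>0$ and a nonzero nef class $\theta^-$, with $f^*\theta^-=\lambda^{-1}\theta^-$, such that the Weil height attached to any divisor $E$ satisfies
\begin{equation}\label{growth}
h_E(P_n)=a\,(E\cdot\theta^-)\,\lambda^n+o(\lambda^n).
\end{equation}
If $E$ is an irreducible curve which is not periodic, then $E\cdot\theta^->0$.
\end{lemma}

\begin{proof}
After a finite extension, we may assume that divisors over $K$ span the space $N^1$ of real numerical classes on $X_{\overline K}$. The map $f^*$ is an isometry of the intersection form. It has nef eigenvectors $\theta^\pm$ with eigenvalues $\lambda^{\pm1}$, which we normalize by $\theta^+\cdot\theta^-=1$. They are isotropic, and their orthogonal complement $W$ is negative definite; see \cite{Cantat, Kaw}.

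Choose divisors representing a basis of $N^1$, and use them to define heights $h_\theta$ which depend linearly on $\theta\in N^1$. By N\'eron's estimate \cite[\S9.3]{BG}, the height of a numerically trivial divisor is $O(\sqrt{1+h})$. Put $t_n=1+h(P_n)$ and $a_n^\pm=h_{\theta^\pm}(P_n)$. Let $b_n$ be the Euclidean norm of the linear form $\theta\mapsto h_\theta(P_n)$ on $W$. Then
\begin{equation}\label{recursion}
a^\pm_{n+1}=\lambda^{\pm1}a^\pm_n+O(\sqrt{t_n}),\qquad b_{n+1}=b_n+O(\sqrt{t_n}).
\end{equation}

The number $s_n=1+|a_n^+|+|a_n^-|+b_n$ is comparable to $t_n$. Fix $\mu$ with $\lambda<\mu<\lambda^2$. By \eqref{recursion} we have $s_{n+1}\le\mu s_n+O(1)$, so that $t_{n+j}=O(\mu^jt_n)$ uniformly in $n$ and $j$. Put $M_n=\max_{i\le n}t_i$, which is $O(\mu^n)$. Summing the errors in \eqref{recursion}, we find that $\lambda^{-n}a_n^+$ has a limit $a$, and that
\[
a_n^+=a\lambda^n+O(\sqrt{t_n}),\qquad a_n^-=O(\sqrt{M_n}),\qquad b_n=O(\mu^{n/2}).
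\]
The coefficient of $\theta^+$ in the class of $E$ is $E\cdot\theta^-$, so \eqref{growth} follows. Taking $E$ ample shows that $a\ge0$.

Suppose that $a=0$. The class $\theta^++\theta^-$ is nef with positive square, so it is the sum of an ample class and an effective real divisor. The orbit is generic, so $P_n$ lies outside that divisor for large $n$. Hence
\[
t_n=O\bigl(|a_n^+|+|a_n^-|+\sqrt{t_n}\bigr)=O(\sqrt{M_n}).
\]
Then $M_n$ is bounded, contrary to hypothesis. Thus $a>0$.

Finally, let $E$ be an irreducible curve with $E\cdot\theta^-=0$. The integral classes $(f^j)^*E$, for $j\ge0$, are bounded in $N^1$. Therefore $(f^j)^*E\equiv E$ for some $j\ge1$. It follows that the class of $E$ lies in $W$, so $f^{-j}(E)\cdot E=E^2<0$. This forces $f^{-j}(E)=E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The orbit is generic, so $P_n\notin D$ for large $n$.

If $X$ is projective, let $\Sigma=M_K$. Then $\sum_v m_v(P_n,D)=h_D(P_n)+O(1)$. By Lemma~\ref{projective}, this is asymptotic to $c\lambda^n$ for some $c>0$.

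If $X=\bA^2$, let $\Sigma=M_K\setminus T$, with $T$ as in Lemma~\ref{henon}. For large $n$ we have $m_v(P_n,D)=0$ at every $v\in T$. The product formula gives
\[
\sum_v m_v(P_n,D)=\sum_v\bigl(-v(F(P_n))\bigr)^+=c\lambda^n+O(1),
\qquad c=\sum_{v\in T}c_v>0 .
\]

In both cases the orbit is $\Sigma$-bounded, $h(P_n)=O(\lambda^n)$, and $\lambda^2>\max\{\lambda,1\}$. So Theorem~\ref{excess} applies with $\alpha=\lambda$. Since $m\le2(m-1)$ for $m\ge2$, we obtain
\[
0\le\sum_v m_v(P_n,D)-\#\{v:m_v(P_n,D)=1\}
\le2\sum_{v\in\Sigma}(m_v(P_n,D)-1)^+
\]
for large $n$, and the right side is $o(\lambda^n)$.
\end{proof}

\begin{remark}\label{vojta}
Let $X$ be projective. The canonical class is fixed by $f^*$, so $K_X\cdot\theta^-=0$ and $h_{K_X}(P_n)=o(\lambda^n)$. Hence, for every finite $S\subset M_K$ and every $\epsilon>0$,
\[
\sum_{v\notin S}\min\{1,m_v(P_n,D)\}\ge h_{K_X+D}(P_n)-\epsilon h(P_n)
\]
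for all large $n$. This is the inequality in Vojta's conjecture with truncated counting function, as stated in \cite{Sil13}.
\end{remark}

\begin{example}\label{shift}
Theorem~\ref{excess} has applications in every dimension $N\ge2$. Let
\[
f(x_1,\dots,x_N)=(x_2,\dots,x_N,\,p(x_N)+ax_1),
\]
where $a\ne0$ and $d=\deg p\ge2$. Solving the recurrence $x_{i+1}=p(x_i)+ax_{i+1-N}$ backwards gives $\deg f^{-j}\le d^{\lceil j/(N-1)\rceil}$. Hence $\lambda_1(f)\le d$ and
\[
\lambda_2(f)=\lambda_{N-2}(f^{-1})\le d^{(N-2)/(N-1)}<d .
\]
The proof of Lemma~\ref{henon} applies to this recurrence, with $w_i=d^i$ and with the induction started at an index $i\ge N$. So the conclusion of Theorem~\ref{main} holds, with $\lambda=d$, for every orbit of unbounded height and every nonempty reduced hypersurface in $\bA^N$.
\end{example}

\section{An analog of a theorem of Zsigmondy}\label{primitive}

Following \cite{Sil13}, we call $v$ a \emph{primitive divisor} of $P_n$ relative to $D$ if $m_v(P_n,D)>0$, while $m_v(P_i,D)=0$ for every $i<n$ with $P_i\notin D$. We call it \emph{simple} if $m_v(P_n,D)=1$.

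\begin{theorem}\label{zsig}
Under the hypotheses of Theorem~\ref{main}, there is a constant $c'>0$ such that the number of simple primitive divisors of $P_n$ is asymptotic to $c'\lambda^n$. In particular, all but finitely many $P_n$ have a primitive divisor. If $D$ is irreducible, then $c'=c$.
\end{theorem}

\begin{proof}
Let $D'$ be the union of those components of $D$ which are not contained in $f^j(D)$ for any $j\ge1$. It is nonempty, since otherwise some component would be periodic. Let $c'$ be the constant which Theorem~\ref{main} attaches to $D'$, and put
\[
A_n=\{v:m_v(P_n,D')>0\}.
\]
Then $\#A_n\sim c'\lambda^n$. In the counts below we may ignore any fixed finite set of places, including those at which the orbit is unbounded.

Let $E$ be a component of $D$ outside $D'$, say $E\subset f^j(D)$ with $j\ge1$. By (L3), outside a fixed finite set of places, $m_v(P_n,E)>0$ implies $m_v(P_{n-j},D)>0$. Thus, for large $n$, all but $O(1)$ of the primitive divisors of $P_n$ lie in $A_n$.

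Conversely, Theorem~\ref{main} for $D$ shows that $m_v(P_n,D)=1$ for all but $o(\lambda^n)$ of the places in $A_n$. It remains to count the places of $A_n$ which occur earlier in the orbit. Fix $J\ge1$. The number of places which occur at an index $i\le n-J$ is at most
\[
\sum_{\substack{i\le n-J\\ P_i\notin D}}\ \sum_v m_v(P_i,D)\le C\lambda^{n-J},
\]
where $C$ does not depend on $J$ or $n$. For $1\le j<J$, the scheme $Z_j=D'\cap f^j(D)$ is finite, by the definition of $D'$. By (L1) and (L3),
\[
\min\{m_v(P_n,D'),\,m_v(P_{n-j},D)\}=m_v(P_n,Z_j)+O_v(1).
\]
By Proposition~\ref{gcd}, only $o(\lambda^n)$ places of $A_n$ occur at the index $n-j$. So at most $(C\lambda^{-J}+o(1))\lambda^n$ places of $A_n$ fail to be simple primitive divisors. Letting $J\to\infty$ finishes the proof.
\end{proof}

Zsigmondy's theorem can also be read as saying that every large $n$ is the order of $a/b$ modulo some prime. For a point on a surface, returning to the starting point imposes two conditions. A reversing symmetry can reduce these to one.

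\begin{theorem}\label{periods}
Let $f$ be an automorphism of $\bA^2$ over $K$ with dynamical degree $\lambda>1$, and let $\iota$ be a polynomial involution with $\iota f\iota=f^{-1}$. Let $P\in\bA^2(K)$ be fixed by $\iota$, and suppose that its forward orbit has unbounded height. Let $S$ be a finite set of places outside which $f$, $\iota$ and $P$ are integral. Let $e\in\{0,1\}$, and suppose that the fixed locus of $\iota f^e$ contains a curve. Then there is a constant $c_e>0$ such that the number of places $v\notin S$ at which the reduction of $P$ has exact period $2n+e$ is asymptotic to $c_e\lambda^n$.
\end{theorem}

\begin{proof}
For $r\ge1$, let $N(r)$ be the number of places $v\notin S$ at which $f^r(P)$ and $P$ have the same reduction. It is finite, because $P$ is not periodic.

For the moment let $e$ be either $0$ or $1$. Let $E_e$ be the subscheme defined by the two coordinates of $\iota f^e-\mathrm{id}$. It is not the whole plane, since otherwise $f=f^{-1}$. We have
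\[
\iota f^e(P_n)=f^{-n-e}(\iota P)=f^{-n-e}(P).
\]
Therefore the reduction of $P$ at $v\notin S$ has period dividing $2n+e$ exactly when $m_v(P_n,E_e)>0$.

The support of $E_e$ is the union of a reduced curve $D_e$, possibly empty, and a finite set $Z_e$. By (L2), outside a fixed finite set of places, $m_v(P_n,E_e)$ is positive exactly when $m_v(P_n,D_e)+m_v(P_n,Z_e)$ is positive. Lemma~\ref{henon} allows us to apply Theorem~\ref{main} to $D_e$ and Proposition~\ref{gcd} to $Z_e$. We obtain
\[
N(2n+e)=(c_e+o(1))\lambda^n,
\]
where $c_e>0$ if $D_e$ is nonempty, and $c_e=0$ otherwise. In particular $N(r)=O(\lambda^{r/2})$ for all $r$.

A proper divisor of $2n+e$ is at most $n$. Hence the number of places at which the period is a proper divisor of $2n+e$ is at most $\sum_{r\le n}N(r)=O(\lambda^{n/2})$. The theorem follows.
\end{proof}

The next corollary answers both parts of the question in \cite[Remark 5.10]{HK} in characteristic zero.

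\begin{cor}\label{HKcor}
Let $s=\pm1$, and let $p\in k[t][x]$ have degree at least two in $x$ and satisfy $p(-sx)=p(x)$. Put $H_t(x,y)=(sy+p(x),\,x)$. Let $P=(a,-sa)$ with $a\in k[t]$, and suppose that the coordinates of $H_t^n(P)$, $n\ge0$, have unbounded degree in $t$. Then for every large even $r$ there is a parameter $t_0\in k$ such that $P(t_0)$ has exact period $r$ under $H_{t_0}$. If $s=-1$, the same holds for every large $r$.
\end{cor}

\begin{proof}
The dynamical degree of $H_t$ is $\deg_x p$. The involution $\iota(x,y)=(-sy,-sx)$ fixes the line $y=-sx$, which contains $P$. The map $\iota H_t(x,y)=(-sx,\,-y-sp(x))$ is also an involution, so $\iota H_t\iota=H_t^{-1}$. When $s=-1$, the map $\iota H_t$ fixes the curve $2y=p(x)$. Now apply Theorem~\ref{periods} with $K=k(t)$ and $S=\{\infty\}$.
\end{proof}

\section{Further directions}\label{further}

Silverman's question was posed over number fields as well as function fields, and we have not answered it over number fields. The argument for Proposition~\ref{gcd} works there, as in \cite{MatGCD}. What is missing is a replacement for Lemma~\ref{jets}, which turns a multiple intersection with a divisor into an intersection in codimension two.

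Over function fields, Theorem~\ref{excess} is useful when the heights grow faster than $\max\{\lambda_1,\lambda_2\}^{n/2}$. This excludes automorphisms with $\lambda_2=\lambda_1^2$, among them many regular affine automorphisms in dimension at least three.

\begin{question}
Does the conclusion of Theorem~\ref{main} hold for dense orbits of unbounded height of every regular automorphism of $\bA^N$ over $K$?
\end{question}

Jets of higher order produce subschemes of higher codimension, and so might at least give the Lang--Siegel property for such maps. To use them, one would need a substitute for Lemma~\ref{jouanolou} for invariant subvarieties of small codimension greater than one.

Finally, our error terms are not effective, because Proposition~\ref{DML} gives no bound for the last time that an orbit meets an auxiliary hypersurface. For the multiples of a non-torsion section of an elliptic surface, tangencies with the zero section occur above only finitely many places \cite{CDMZ, UU}. This suggests that much more than Theorem~\ref{main} may be true.

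\begin{question}
In the setting of Theorem~\ref{main}, is $\sum_v(m_v(P_n,D)-1)^+$ bounded by $O(\beta^n)$ for some $\beta<\lambda$? Is this true for every $\beta>1$?
\end{question}

\end{document}
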